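\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Gh}{\widehat{\mathbb{G}}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\Sec}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}

\begin{document}
\title{Spectrally disjoint polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every rational polygon the spectrum of the billiard flow in almost every direction is singular with respect to any given measure. It follows that the flows in almost every pair of directions are spectrally singular and have a uniquely ergodic product, which answers a question of Chaika and Forni. We deduce that the billiard flow in a typical polygon is disjoint from any given ergodic flow.
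\end{abstract}
\maketitle

\section{Introduction}

A billiard ball in a polygon travels at unit speed and bounces off the sides like a ray of light off a mirror. The polygon is rational if the linear parts of the reflections in its sides generate a finite group. The phase space then splits into invariant surfaces, indexed by the direction, which are copies of a single translation surface. The restrictions of the billiard flow and of the billiard map to them are the directional flows and the directional maps. Kerckhoff, Masur and Smillie proved that these are uniquely ergodic in almost every direction \cite{KMS}, and Katok proved that they are never mixing \cite{Ka}. The eigenvalues of the flows are by now well understood. After the work of Avila and Forni \cite{AF} and of Avila and Delecroix \cite{AD}, Arana-Herrera, Chaika and Forni determined the rational polygons that are weakly mixing in almost every direction \cite{ACF}. Chaika and Forni showed that on every translation surface a given nonzero number is an eigenvalue only for a null set of directions \cite{CF}.

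The continuous part of the spectrum has been understood only when the system is allowed to vary. Veech proved that almost every interval exchange is rigid, and so has singular spectrum \cite{Ve}. Chaika proved that any given ergodic transformation is disjoint from almost every interval exchange \cite{Ch}. Chaika and Hubert proved that the flows in almost every pair of directions are disjoint, for almost every surface in any $\SL$-orbit \cite{CH}. These theorems say nothing about a given billiard table, since billiard surfaces form a null set. Chaika and Forni asked whether on \emph{every} translation surface the flows in almost every pair of directions are spectrally singular, and whether their product is uniquely ergodic \cite[\S1.2]{CF}.

For irrational polygons, most results come from approximation by rational ones, a method due to Zemlyakov and Katok \cite{ZK}. They concern typical polygons, meaning those in a dense $G_\delta$ set. A typical polygon is ergodic \cite{KMS}. Bobok and Troubetzkoy showed that its billiard map is topologically weakly mixing, and asked about measure theoretic properties beyond ergodicity \cite{BT}. Chaika and Forni then showed that its flow is weakly mixing \cite{CF}. Two recent preprints prove ergodicity and weak mixing of the flow in every irrational triangle by an analytic method \cite{O1,O2}.

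In the eigenvalue theorem of Chaika and Forni the spectrum is compared with a point mass. Our main result replaces the point mass by an arbitrary measure.

\begin{theorem}\label{t1}
Let $P$ be a rational polygon and let $\rho$ be a finite Borel measure on $\R$. For almost every direction, the spectral measure of every function of mean zero under the directional flow is singular with respect to $\rho$. The same holds for the directional map if $\rho$ is a non-atomic finite measure on the circle.
\end{theorem}

In particular the spectrum is purely singular in almost every direction.

\begin{corollary}\label{c1}
Let $P$ be a rational polygon.
\begin{enumerate}[(a)]
\item Any given measure preserving flow is disjoint from almost every directional flow of $P$. Any given weakly mixing transformation is disjoint from almost every directional map of $P$.
\item The flows in almost every pair of directions are spectrally singular.
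\item Let $r\ge2$. For almost every $r$-tuple of directions the product of the $r$ directional flows is uniquely ergodic, and each of its orbits that is defined for all positive times is equidistributed.
\end{enumerate}
\end{corollary}

The statements about flows are proved for all translation surfaces, so both parts of the question of Chaika and Forni have a positive answer. By approximation we obtain a result on the full phase space of irrational polygons.

\begin{theorem}\label{t2}
Let $k\ge3$. For each ergodic flow there is a dense $G_\delta$ set of $k$-gons whose billiard flow is disjoint from it. For each weakly mixing transformation there is a dense $G_\delta$ set of $k$-gons whose billiard map is disjoint from it. The pairs of $k$-gons with disjoint billiard flows form a dense $G_\delta$ set.
\end{theorem}

We do not settle the question, also raised in \cite{BT}, of whether some polygonal billiard is strongly mixing.

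The proofs in \cite{Ch,CH} place rigidity times in a prescribed set of density one by moving the system. On a fixed surface this freedom is absent, and we use no rigidity times. Near a direction in which the surface is almost a union of cylinders, an orbit consists of long periodic stretches. A product of difference operators annihilates these stretches and detects only the passages from one cylinder to the next. The rate of these passages grows linearly with the slope. On the other hand, a part of the spectrum that is absolutely continuous with respect to $\rho$ is nearly independent of the slope on small scales. Comparing the two at all scales, in the spirit of Kakutani's theorem on product measures \cite{Kak}, forces $\rho$ to have an atom. The cylinders are supplied by the theorems of Smillie and Weiss \cite{SW} and of Eskin, Mirzakhani and Mohammadi \cite{EMM}.

Section \ref{s2} contains the definitions and the results that we quote. In Section \ref{s3} we state and prove a version of Theorem \ref{t1} for translation surfaces. Corollary \ref{c1} and Theorem \ref{t2} are deduced in Section \ref{s4}.

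\section{Definitions and background material}\label{s2}

\subsection{Spectral measures and joinings}
Let $\G$ be $\R$ or $\Z$, with dual group $\Gh=\R$ or $\R/2\pi\Z$. Let $\G$ act on a standard finite measure space, preserving the measure, and let $U_t$ be the associated unitary operators. The \emph{spectral measure} of $f\in L^2$ is defined by $\langle U_tf,f\rangle=\int e^{i\lambda t}\,d\sigma_f(\lambda)$. The functions whose spectral measure is singular with respect to a given measure form a closed subspace. The \emph{reduced spectral type} is the class of $\sum_j2^{-j}\sigma_{f_j}$, where the $f_j$ are dense in the unit ball of the functions of mean zero. Two systems are \emph{spectrally singular} if their reduced spectral types are mutually singular.

A \emph{filter} is a finitely supported complex measure $h$ on $\G$. We write $\|h\|$ for its total variation and $\hat h(\lambda)=\sum_t h(t)e^{-i\lambda t}$. The function $\sum_t h(t)U_{-t}f$ has spectral measure $|\hat h|^2\sigma_f$, and its values along an orbit are obtained from those of $f$ by convolution with $h$. The functions $\hat h$ are dense in $L^2$ of any finite measure on $\Gh$.

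A \emph{coupling} of two probability preserving systems is a measure on the product space with the given marginals, and a \emph{joining} is an invariant coupling. The systems are \emph{disjoint} if the product measure is their only joining \cite{Fu}.
\begin{enumerate}[(i)]
\item Spectrally singular systems are disjoint \cite{HP}.
\end{enumerate}

\subsection{The billiard and its unfolding}
We refer to \cite{MT} for details. The billiard flow preserves the normalized product of area and angle, and the billiard map preserves the induced measure on the boundary. Orbits that hit a corner form a null set and are discarded. We regard the simply connected $k$-gons as an open subset of $\R^{2k}$.

A rational polygon $P$ unfolds to a translation surface $M$ tiled by finitely many copies of $P$. For all but finitely many $\theta$, the directional flow is the unit speed straight line flow $\phi^\theta$ on $M$. The directional map is the first return map of $\phi^\theta$ to the union $\Sec$ of the sides of the tiles, and it preserves the flux measure on $\Sec$. There is a constant $c_0\ge1$ such that a straight segment of length $d$ transverse to $\Sec$ meets $\Sec$ at least $d/c_0-1$ and at most $c_0(d+1)$ times.

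The following facts hold on every translation surface.
\begin{enumerate}[(i)]\addtocounter{enumi}{1}
\item For almost every $\theta$ the flow $\phi^\theta$ is uniquely ergodic, and all its infinite forward orbits are equidistributed \cite{KMS}.
\item For each $\alpha\ne0$, the set of $\theta$ for which $\phi^\theta$ has the eigenvalue $\alpha$ is null \cite[Theorem 1.3]{CF}.
\end{enumerate}

\subsection{The action of $\SL$}
The \emph{height} of a vector $(x,y)$ is $|y|$ and its \emph{slope} is $x/y$. Put
\[
u_s(x,y)=(x-sy,y),\qquad g_T(x,y)=(Tx,y/T),
\]
so that $g_Tu_s=u_{T^2s}g_T$. These matrices act on each stratum of translation surfaces of area one. Let $N$ be a surface in such a stratum.
\begin{enumerate}[(i)]\addtocounter{enumi}{3}
\item The closure of $\SL N$ contains a surface that is a union of vertical cylinders and vertical saddle connections \cite{SW}.
\item If an open set $\U$ meets the closure of $\SL N$ and $I$ is an interval, then there are arbitrarily large $R$ such that $g_Ru_sN\in\U$ for some $s\in I$. This follows from \cite[Theorems 2.1 and 2.10]{EMM}, by which the arcs $\{g_{e^t}u_sN:s\in I\}$, averaged over $t$, equidistribute with respect to a measure whose support is the orbit closure.
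\item There is a compact subset $\K$ of the stratum with the following property. For each bounded interval $I$ and all $T$ that are large in terms of $I$ and $N$, we have $g_Tu_sN\in\K$ for at least half of the $s\in I$.
\end{enumerate}
Fact (vi) follows from \cite[Theorem 6.3]{MW}. That theorem gives constants $C,\gamma,\varepsilon_0>0$ such that, if every saddle connection reaches length $\varepsilon_0$ somewhere on a horocycle arc, then the proportion of the arc on which some saddle connection is shorter than $\varepsilon$ is at most $C\varepsilon^\gamma$. The hypothesis holds on $\{g_Tu_sN:s\in I\}$ for large $T$, because $\sup_{s\in I}|x-sy|$ is bounded below over the holonomy vectors $(x,y)$ of the saddle connections of $N$. The surfaces with no saddle connection shorter than $\varepsilon$ form a compact set.

\section{Proof of Theorem \ref{t1}}\label{s3}

We prove the following more general statement.

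\begin{theorem}\label{t3}
Let $M$ be a translation surface and $\rho$ a finite Borel measure on $\R$. For almost every $\theta$ the reduced spectral type of $\phi^\theta$ is singular with respect to $\rho$. If $M$ is the unfolding of a rational polygon, then the same holds for the first return map to $\Sec$ and any non-atomic finite measure $\rho$ on the circle.
\end{theorem}

We begin with some reductions. Facts (ii) and (iii) take care of the countably many atoms of $\rho$, so we assume that $\rho$ is non-atomic. We replace $M$ by a connected double cover branched over all its singular points, all the corners of the tiles if there are any, and a suitable finite set off $\Sec$. Spectral measures of functions on $M$ are spectral measures on the cover, so nothing is lost. Now the genus is at least two and the corners are singular points. We scale the area to one, which at most dilates $\rho$.

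After a rotation it suffices to treat the directions $(s,1)$ with $s\in[0,1]$. An interval $[j4^{-n},(j+1)4^{-n})$ is said to have \emph{level} $n$. We fix such an interval $J_*\subset[0,1]$. In the case of the map we require that its closure contain the slope of no side; such intervals cover almost all of $[0,1]$.

We treat the two cases together. For the flow, $\G=\R$, the phase space is $X=M$, and we set $c_0=1$. For the map, $\G=\Z$ and $X=\Sec$ with the flux measure of the direction $(s,1)$. Fix a function $f$ that is Lipschitz on $M$, respectively on each side in $\Sec$, and let $\sigma_s$ be its spectral measure in the direction $(s,1)$. A countable family of such functions is dense in $L^2$ for all $s$ at once. It therefore suffices to prove that $\sigma_s\perp\rho$ for almost every $s\in J_*$.

The constants $B,C,C_1,C_2,C_3$ below depend only on $M$ and $c_0$. The constants implied by $O(\cdot)$, and the meaning of ``large'', may also depend on $f$ and $J_*$.

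\subsection{Combs}
Put $\kappa=10c_0^2$. A \emph{$B$-comb} on a surface $N$ consists of an interval $\Theta\subset[0,1]$ of length at least $1/B$ and a union $\Gamma$ of at most $B$ saddle connections with disjoint interiors, called \emph{edges}. We require that $\Gamma$ contain all the singular points and that the following hold.
\begin{enumerate}[(C1)]
\item Every edge has height in $[1,B]$ and slope in $[0,\inf\Theta)$.
\item Every component $A$ of $N\setminus\Gamma$ is an annulus, the quotient of a strip $\{\alpha(y)<x<\beta(y)\}$ by a translation of height $H_A\le B$. The graphs of $\alpha$ and $\beta$ are concatenations of edges, and $0<\beta-\alpha\le B$.
\item A line with slope in $\Theta$ traverses each of these strips in a height that is at least $\kappa\sum_AH_A$ and at most $B$.
\end{enumerate}
Note that $H_A$ is the sum of the heights of the edges on either side of $A$.

\begin{lemma}\label{l1}
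For each compact subset of a stratum there is a $B$ such that every surface in this set carries a $B$-comb.
\end{lemma}

\begin{proof}
Fix $N$, and let $N_\infty$ be given by (iv). Let $\Gamma$ be the union of its vertical saddle connections, and let its cylinders have circumferences $H_A$ and widths $W_A$. Choose $\delta\in(0,1/10)$ so that $W_A/(2\delta)>2\kappa\sum_{A'}H_{A'}$ for all $A$. Under a small deformation of $N_\infty$ the edges of $\Gamma$ persist, and so does a triangulation of each cylinder. Hence on a small neighborhood $\U$ of $N_\infty$ the edges have slopes in $(-\delta/2,\delta/2)$ and heights bounded away from zero, and the complementary components are quotients of strips with widths close to $W_A$. Lines with slope in $[\delta,2\delta]$ traverse these strips in a bounded height that exceeds $\kappa\sum_AH_A$.

By (v) there are $s\in[1/3,2/3]$ and an arbitrarily large $R$ with $g_Ru_sN\in\U$. The matrix $(g_Ru_s)^{-1}$ multiplies heights by $R$, divides horizontal lengths by $R$, and changes the slope $s'$ to $s+s'/R^2$. If $R$ is large, it therefore carries the structure just described to a $B$-comb on each surface of $(g_Ru_s)^{-1}\U$, with $B$ independent of the surface. This set is a neighborhood of $N$, and we conclude by compactness.
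\end{proof}

Let $\K$ be given by (vi), and fix the $B$ given by Lemma \ref{l1} for $\bigcup_{|t|\le1}u_t\K$. Let $J$ be an interval of level $n$ with left endpoint $s_J$, and put $T=2^n$, so that $|J|=T^{-2}$. We call $J$ \emph{good} if $g_Tu_{s_J}M$ carries a $B$-comb. This is the case whenever $g_Tu_sM\in\K$ for some $s\in J$. Thus
\begin{enumerate}[(i)]\addtocounter{enumi}{6}
\item for each interval $J_0\subset J_*$ of some level and all sufficiently large $n$, the good intervals of level $n$ cover at least half of $J_0$.
\end{enumerate}

\subsection{The values of $f$ along an orbit}

\begin{lemma}\label{l2}
There is an integer $C_1$ with the following property. Let $J\subset J_*$ be a good interval of large level $n$, and let $T=2^n$. There are an interval $J'\subset J$ with $|J'|\ge|J|/C_1$ and a connected directed graph, with at most $C_1$ vertices and edges, that carries the following data.
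\begin{enumerate}[(a)]
\item Each vertex $A$ has a function $F_A$ on $\G$, bounded by $\sup|f|$, with a period $\ell_A\in[T/C_1,C_1T]$.
\item Each edge $e$ from $A$ to $A'$ has a translate $F_e^-$ of $F_A$ and a translate $F_e^+$ of $F_{A'}$. We let $F_e$ be equal to $F_e^-$ on $t<0$ and to $F_e^+$ on $t\ge0$.
\item Each edge has a function $r_e$ on $J'$ with $0<r_e\le C_1/T$ and $r_e'\ge T/2$.
\end{enumerate}
Put $L=T+\sum_A\ell_A$. For $s\in J'$ the space $X$ is partitioned, up to a null set, into orbit segments. Each segment has a type $e$, and the segments of type $e$ have transverse measure $r_e(s)$. A segment of type $e$ can be written as $\{x_t:t\in I\}$, where $[0,L]\subset I\subset[-C_1T,C_1T]$ and
\begin{equation}\label{e1}
f(x_t)=F_e(t)+O(1/T)\qquad\text{for }t\in I+[-L,0].
\end{equation}
\end{lemma}

\begin{proof}
Transport the comb back to $M$. The interval $\Theta$ becomes $J'$. An edge $e$ now has slope $s_e\in J$ and height $H_e\in[T,BT]$. The annuli have heights $H_A\in[T,BT]$ and horizontal widths at most $B/T$. Our graph has the annuli as vertices, and $e$ is directed from the annulus on its left to the annulus on its right. The graph is connected because $M$ is.

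For $s\in J'$ the orbits cross every edge from left to right. The flux through $e$ is
\[
r_e(s)=\omega(s)H_e(s-s_e),\qquad \omega(s)=(1+s^2)^{-1/2}.
\]
This gives (c), since $\omega\ge2^{-1/2}$, $|\omega'|\le1$ and $0<s-s_e\le T^{-2}$. We call the part of an orbit between two successive crossings of $\Gamma$ a \emph{visit}. By (C3), a visit has height between $\kappa\sum_AH_A$ and $BT$.

\emph{The flow.} Put $\omega_J=\omega(s_J)$ and $\ell_A=H_A/\omega_J$. Let $F_A(t)$ be the value of $f$ at the point of the left boundary of the strip with $y=\omega_Jt$. This function is Lipschitz, uniformly in $T$, and $f(x,y)=F_A(y/\omega_J)+O(1/T)$ on the closed strip. Define $F_e^\pm$ by placing the origin of $y$, in both strips adjacent to $e$, at the lower end of $e$. On $[0,H_e/\omega_J]$ both functions approximate $f$ along $e$, so they differ there by $O(1/T)$.

Parametrize an orbit that crosses $e$ at $y=y_0$ so that the crossing occurs at time $t_0=y_0/\omega_J$. Along the orbit, $y/\omega_J$ grows at the rate $1+O(T^{-2})$. Hence \eqref{e1} holds throughout the two visits adjacent to the crossing.

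\emph{The map.} The sides in $\Sec$ have their endpoints on $\Gamma$, and they are uniformly transverse to all directions with slope in $J_*$. So $\Sec$ meets each open strip in disjoint segments of length $O(1/T)$ that join its two boundary curves. Number these segments upwards by $\Z$. The translation of the strip shifts the numbering by an integer $\ell_A$. Let $F_A(j)$ be the value of $f$ at the midpoint of the $j$th segment. During a visit an orbit meets consecutive segments in increasing order. A piece of a visit of height $H_A$, followed by a horizontal segment of length at most $B/T$, goes once around $A$. Counting its intersections with $\Sec$ gives $H_A/(2c_0)\le\ell_A\le2c_0H_A$ for large $T$.

Define $F_e^\pm$ by renumbering so that an orbit crossing $e$ very near its lower end meets segment $-1$ just before the crossing and segment $0$ just after it. Suppose that an orbit crosses $e$ at a point with exactly $t_0$ points of $\Sec$ below it in the interior of $e$. Then it meets segment $t_0-1$ just before the crossing and segment $t_0$ just after it. For $0\le j<t_0$ the two segments numbered $j$ are adjacent pieces of one side, so $F_e^-(j)=F_e^+(j)+O(1/T)$. Again \eqref{e1} holds throughout the two adjacent visits.

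In both cases $0\le t_0\le L$ and $L\le3c_0\sum_AH_A$. By the choice of $\kappa$, each visit lasts at least $3L$ units of time when $T$ is large, and it lasts at most $CT$. Cut every orbit at the middle of each visit, and give each resulting segment the type of the edge that it crosses. These segments have the required properties.
\end{proof}

\subsection{The estimate at one scale}
For each good $J$ of large level we fix the data of Lemma \ref{l2}. We also choose one of the periods $\ell_A$ and call it $\ell=\ell(J)$. Let $p$ be the convolution of the filters $\delta_0-\delta_{\ell_A}$ over all vertices $A$. Then $p*F_A=0$ for every $A$, and
\begin{equation}\label{e2}
|\hat p(\lambda)|^2\le4^{C_1}\sin^2(\lambda\ell/2).
\end{equation}

\begin{lemma}\label{l3}
Let $h$ be a filter supported in $[0,T]$, and put
\[
a(s)=\int|\hat p|^2|\hat h|^2\,d\sigma_s,\qquad
b(s)=\int\sin^2(\lambda\ell/2)\,|\hat h|^2\,d\sigma_s .
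\]
Let $a^+$ and $a^-$ be the mean values of $a$ on the right and left halves of $J'$. Then for all $s\in J'$,
\[
b(s)\le C_2(a^+-a^-)+O(\|h\|^2/T).
\]
\end{lemma}

\begin{proof}
We may assume that $\|h\|=1$. Put $z_e=p*h*F_e$ and $Z=\sum_e\|z_e\|^2_{L^2(\G)}$. The filter $p*h$ is supported in $[0,L]$ and annihilates $F_e^\pm$, so $z_e$ vanishes outside $[0,L]$. Now $a(s)$ is the squared norm in $L^2(X)$ of the function obtained by applying $p*h$ to $f$. On an orbit segment of type $e$ this function equals $z_e+O(1/T)$, by \eqref{e1}. Therefore
\[
a(s)=\sum_er_e(s)\|z_e\|^2+O(1/T)\qquad(s\in J').
\]
Since $r_e'\ge T/2$ and $|J'|\ge1/(C_1T^2)$, we obtain
\begin{equation}\label{e3}
a^+-a^-\ge\frac{Z}{4C_1T}-O(1/T).
\end{equation}

Let $v=(\delta_0-\delta_\ell)*h$. In the same way,
\begin{equation}\label{e4}
4b(s)\le\frac{C_1}{T}\sum_e\|v*F_e\|^2_{L^2[-C_1T,C_1T]}+O(1/T).
\end{equation}
It remains to bound the sum in \eqref{e4} by $CZ$.

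The function $D_e=h*(F_e-F_e^-)$ vanishes for $t<0$ and satisfies $p*D_e=z_e$. It is thus recovered from $z_e$ by convolving with $\sum_{j\ge0}\delta_{j\ell_A}$ for each $A$ in turn. On $t\le3C_1T$ only the terms with $j\le3C_1^2$ contribute. Hence
\begin{equation}\label{e5}
\|D_e\|_{L^2(-\infty,3C_1T]}\le C\|z_e\|.
\end{equation}

Let $n_A$ be the $L^2$ norm over one period of the $\ell_A$-periodic function $v*F_A$. Its norm on an interval of length between $C_1T$ and $2C_1T$ lies between $n_A$ and $Cn_A$. If $e$ goes from $A$ to $A'$, then
\[
v*F_e^+-v*F_e^-=(\delta_0-\delta_\ell)*D_e\qquad\text{on }t\ge T+\ell .
\]
Take norms on $[T+\ell,T+\ell+C_1T]$ and use \eqref{e5}. This gives $n_{A'}\le Cn_A+C\|z_e\|$, and the same inequality with $A$ and $A'$ exchanged. At the vertex with period $\ell$ we have $n_A=0$. The graph is connected and has bounded size, so $n_A\le C\sqrt Z$ for all $A$.

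Finally $v*F_e=v*F_e^-+(\delta_0-\delta_\ell)*D_e$. By \eqref{e5}, the sum in \eqref{e4} is at most $CZ$. Comparing with \eqref{e3} proves the lemma.
\end{proof}

\subsection{Summing over the scales}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\sigma$ be the measure $d\sigma_s(\lambda)\,ds$ on $J_*\times\Gh$. By Fubini's theorem it suffices to show that $\sigma$ is singular with respect to $ds\otimes\rho$. Suppose that it is not. Fix $q$ with $2^q\ge4C_1$. Let $\eta>0$ be a small number, which will depend only on $C_1$ and $C_2$.

We first localize. Differentiate $\sigma$ with respect to $ds\otimes\rho$ along the nested partitions into products of an interval of level $n$ and a dyadic interval. At a Lebesgue point with positive density $c$ we find a rectangle $Q=J_0\times I$ such that $\nu=c\,ds\otimes\rho$ satisfies $|\sigma-\nu|(Q)<\eta\,\nu(Q)$. From now on both measures are restricted to $J_0\times\Gh$. Approximate the indicator function of $I$ in $L^2(\sigma+\nu)$ by the transform of a filter $h_0$. Then $w=|\hat h_0|^2$ satisfies
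\begin{equation}\label{e6}
\int w\,d|\sigma-\nu|<\eta\int w\,d\nu .
\end{equation}
Translating $h_0$ does not change $w$, so we may assume that $h_0$ is supported in $[0,2^{n_0-1}]$. We take $n_0$ larger than the level of $J_0$, and so large that (vii) and Lemmas \ref{l2} and \ref{l3} apply at all levels $n\ge n_0$.

For $s\in J_0$ and $n\ge n_0$, let $J$ be the interval of level $n$ that contains $s$. Put $\ell_n(s)=\ell(J)$ if $J$ is good, and $\ell_n(s)=0$ otherwise. Define
\[
w_n(s,\lambda)=w(\lambda)\prod_{\substack{n_0\le m<n\\ m\equiv n\ (q)}}\cos^2\frac{\lambda\ell_m(s)}2,
\qquad
d_n=w_n\sin^2\frac{\lambda\ell_n(s)}2 .
\]
The sum of the $d_n$ telescopes along each residue class modulo $q$, which gives
\begin{equation}\label{e7}
\sum_{n\ge n_0}d_n=w\Psi,\qquad
\Psi=\sum_{j=0}^{q-1}\Bigg(1-\prod_{\substack{n\ge n_0\\ n\equiv j\ (q)}}\cos^2\frac{\lambda\ell_n(s)}2\Bigg).
\end{equation}
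Note that $\sin^2(\lambda\ell_n(s)/2)\le\Psi\le q$ for every $n\ge n_0$.

Let $J\subset J_0$ be good of level $n\ge n_0$, and let $T=2^n$. On $J$ the functions $w_n$ and $d_n$ do not depend on $s$. Moreover $w_n=|\hat h|^2$, where $h$ is the convolution of $h_0$ with the filters $(\delta_0+\delta_{\ell_m})/2$. The sum of these $\ell_m$ is at most $2C_12^{n-q}\le T/2$. Hence $h$ is supported in $[0,T]$, and $\|h\|\le\|h_0\|$. We apply Lemma \ref{l3} to $h$. Put
\[
\varepsilon_J=\int_{J\times\Gh}d_n\,d|\sigma-\nu| .
\]
The integrals of $|\hat p|^2w_n$ against $\nu$ over the two halves of $J'$ are equal. Together with \eqref{e2}, this gives
\[
a^+-a^-\le\frac{2\cdot4^{C_1}}{|J'|}\,\varepsilon_J .
\]
Since $\nu$ is a product measure,
\begin{align*}
\int_{J\times\Gh}d_n\,d\nu
&=\frac{|J|}{|J'|}\int_{J'\times\Gh}d_n\,d\nu
\le\frac{|J|}{|J'|}\Big(\int_{J'}b(s)\,ds+\varepsilon_J\Big)\\
&\le C_3\,\varepsilon_J+O\big(\|h_0\|^2|J|\,2^{-n}\big),
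\end{align*}
where $C_3$ depends only on $C_1$ and $C_2$. On the intervals that are not good, $d_n$ vanishes. We sum over all $J$ and all $n\ge n_0$, and use \eqref{e6} and \eqref{e7}:
\[
\int w\Psi\,d\nu\le C_3q\eta\int w\,d\nu+O\big(\|h_0\|^22^{-n_0}\big).
\]
Increasing $n_0$, we may assume that the right side is at most $2C_3q\eta\int w\,d\nu$. Consequently the set
\[
E=\Big\{\lambda:\ \frac1{|J_0|}\int_{J_0}\Psi(s,\lambda)\,ds\le2C_3q\eta\Big\}
\]
has positive $\rho$-measure.

Since $\rho$ has no atoms, $E$ contains two points $\lambda,\lambda'$ at an arbitrarily small distance $d>0$. So we can choose them, together with an $n\ge n_0$, such that $1/2<C_12^nd\le1$. If $s$ lies in a good interval of level $n$, then $\ell=\ell_n(s)$ satisfies $1/(2C_1^2)\le d\ell\le1$. Hence
\[
|\sin(\lambda\ell/2)|+|\sin(\lambda'\ell/2)|\ge\sin(d\ell/2)\ge\frac1{8C_1^2},
\]
and so $\Psi(s,\lambda)+\Psi(s,\lambda')\ge1/(128C_1^4)$. By (vii) this holds for at least half of the $s\in J_0$. It follows that
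\[
4C_3q\eta\ge\frac1{256C_1^4},
\]
which is false if $\eta$ was chosen small enough. This proves Theorem \ref{t3}, and with it Theorem \ref{t1}.
\end{proof}

\section{Proofs of Corollary \ref{c1} and Theorem \ref{t2}}\label{s4}

\begin{proof}[Proof of Corollary \ref{c1}]
For (a), apply Theorem \ref{t3} to the reduced spectral type of the given system and use (i). In the weakly mixing case this measure has no atoms.

The reduced spectral type of $\phi^\theta$ is represented by a measure $\tau_\theta$ that depends measurably on $\theta$, and mutual singularity is a Borel condition on pairs of measures. Theorem \ref{t3} and Fubini's theorem therefore give (b). They also show that for almost every $(\theta_1,\dots,\theta_r)$ and each $2\le j\le r$,
\[
\tau_{\theta_j}\perp(\delta_0+\tau_{\theta_1})*\dots*(\delta_0+\tau_{\theta_{j-1}}).
\]
By (i), $\phi^{\theta_j}$ is then disjoint from the product of the preceding flows. By (ii) we may assume that each $\phi^{\theta_j}$ is uniquely ergodic. An invariant probability measure of the product has all its marginals equal to area, so by induction on $j$ it is the product measure.

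Consider finally an infinite forward orbit of the product and a weak limit of its empirical measures on $M^r$. By (ii) the marginals of this limit are equal to area. The time $t$ map is therefore continuous almost everywhere for the limit, which is thus invariant. So the limit is the product measure, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We use del Junco's observation that disjointness is a $G_\delta$ condition \cite{dJ}. For two systems $(\phi,m)$ and $(\psi,\mu)$ and bounded functions $f,g$, put
\[
\Delta_T(f,g)=\sup_\xi\Big|\int\frac1T\int_0^Tf(\phi_tx)\,g(\psi_ty)\,dt\,d\xi(x,y)-\int f\,dm\int g\,d\mu\Big|.
\]
The supremum is over all couplings $\xi$, and for maps the time integral is a sum over $0\le t<T$. If $\inf_T\Delta_T(f,g)=0$ for all $f,g$ in countable families that are dense in $L^2$, then the systems are disjoint, since joinings are invariant couplings. Conversely, if they are disjoint then $\Delta_T(f,g)\to0$. Indeed the couplings form a compact set for convergence on products of bounded functions, and any limit of their time averages as $T\to\infty$ is a joining.

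Regard the phase space of the billiard flow as a subset of $\R^2\times\mathbb S^1$. For the billiard map use as coordinates the number of the side, the normalized position on it, and the angle. Take $f$ in a fixed countable family of bounded continuous functions of these coordinates that is dense in $L^2$ for every polygon. Suppose that $P_j\to P$. The invariant measures converge in total variation. Almost every orbit in $P$ avoids the corners up to time $T$, and at almost every time in $[0,T]$ it is the limit of the orbits in $P_j$ with the same initial condition. Hence the invariant measures of $P_j$ and $P$ can be coupled so that the functions $t\mapsto f(\phi_tx)$ on $[0,T]$ are close in mean. Gluing this coupling to $\xi$ shows that $\Delta_T(f,g)$ is continuous in the polygon. It is jointly continuous if both systems are billiards. The three sets in the theorem are therefore $G_\delta$ sets.

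To prove density, let $P$ be rational. Let $(\psi,\mu)$ be an ergodic flow, respectively a weakly mixing transformation, and let $\xi$ be a joining with the billiard in $P$. Disintegrate $\xi$ over the invariant surfaces of $P$ into invariant measures $\xi_\theta$. The first marginal of $\xi_\theta$ is the invariant probability measure of the directional system that we have been using. The second marginals are $\psi$-invariant and average to $\mu$, so by ergodicity almost all of them equal $\mu$. By Corollary \ref{c1}(a) almost every $\xi_\theta$ is a product measure, and hence so is $\xi$.

Thus the billiard in every rational polygon is disjoint from $\psi$. Rational $k$-gons are dense, which proves the first two assertions. The $k$-gons with ergodic flow are dense as well \cite{KMS}, and each of them forms a disjoint pair with every rational $k$-gon. This proves the third assertion.
\end{proof}

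The first two assertions of Theorem \ref{t2} hold, with the same proof, in any Baire space of polygons in which the rational ones are dense. The right triangles are an example.

\section{Open problems}

Corollary \ref{c1} concerns almost every pair of directions. It would be interesting to know when there is a set of directions of full measure in which any two flows are disjoint, unless a symmetry of the surface relates them.

Our argument compares each direction with its neighbors, and gives no information about an individual one. We do not know whether a directional flow in a rational polygon can have an absolutely continuous component in its spectrum.

Theorem \ref{t2} does not exhibit a specific pair of irrational polygons with disjoint flows, and it does not say whether almost every pair has this property. The existence of a polygon whose billiard flow or billiard map is strongly mixing remains open.

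\end{document}
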